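# An Optimal Algorithm for Convex Layers in Three Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the convex layers of $n$ points in 3-d can be computed in $O(n\log n)$ expected time. This is optimal, and it matches the bound that Chazelle obtained for 2-d in 1985. The best previous bound in 3-d was $O(n\log^4 n)$, due to Chan (2020).

The previous near-linear algorithms keep all the points in a dynamic convex hull structure. Ours uses such structures only for a sparse sample and for small groups of points. Its main ingredient is a static decomposition of an arbitrary point set into two parts. One part is covered by cells of which every line meets few. The other part has no large subset that is close to convex position.

## 1 Introduction

**Convex layers: the problem.** Given $n$ points, remove the vertices of their convex hull, and repeat until nothing is left. The sets removed in the successive rounds are the *convex layers*, or onion layers. They are a classical tool in robust statistics and in range searching.

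In 2-d, Overmars and van Leeuwen [18] computed the layers in $O(n\log^2n)$ time, and Chazelle [7] reached the optimal $O(n\log n)$. The complexity in 3-d has remained open, and progress has followed that on dynamic convex hulls. Agarwal and Matoušek [2] obtained $O(n^{1+\varepsilon})$ time. Chan [5] obtained $O(n\log^6n)$ expected time, Kaplan et al. [15] removed one logarithm from his data structure, and Chan [6] removed another, giving $O(n\log^4n)$. Wang [21] recently announced a further improvement by almost a logarithmic factor, but the current version of that paper reports an error that invalidates its main result.

**Our main result.** We determine the randomized complexity of the problem. We work on the real RAM and assume general position: no four points are coplanar.

**Theorem 1.1.** *There is a Las Vegas algorithm that computes the convex layers of $n$ points in $\mathbb R^3$ in $O(n\log n)$ expected time.*

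The bound is optimal in any decision tree model with constant branching. Indeed, the vertices of $n/4$ nested tetrahedra can be labeled so as to give $2^{\Omega(n\log n)}$ different answers.

**Techniques.** We store most points in *packets*, each enclosed in a convex cell, and ignore a packet while its cell is inside the current hull. Afshani, Barbay, and Chan [1] prune cells of a simplicial partition in this way to compute a single 3-d hull, and use crossing numbers to count the surviving points. Peeling raises two further difficulties.

First, the packets must be made before the future hulls are known, and these hulls can have nearly as many facets as there are points. A bound on the number of cells crossed by one plane is then of no use. We control the number of cells met by a *line* instead. Using iterative reweighting [9, 16], we greedily extract cells of which every line meets few. The key observation is that the greedy process can stop only when the remaining points have no large subset that is close to convex position. In that case no convex surface comes near many of them, and they too are easy to pack.

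Second, a point from an opened packet may survive many more rounds and must be packed again. We use a version of the logarithmic method [4] over the rounds. A point is repacked many times, so one repacking cannot be allowed $\Theta(\log n)$ time per point. We show that the old cells carry enough information to find the new ones in time logarithmic in the size of a group.

**Related work.** In 2-d, Hershberger and Suri [14] gave another optimal algorithm, and Nielsen [17] an output-sensitive one. Sharir and Zaban [20] studied partitions of sets in which every point is shallow, with respect to crossings by hyperplanes. The fact that the Dobkin–Kirkpatrick hierarchy yields cells of which every line meets few is known; see, for example, Har-Peled and Jones [13].

## 2 Warm-Up: Hulls of Random Samples

Let $P$ be the input, and let $P_t$ be the set of points that are *live* at the start of round $t$. We stop when at most $\sqrt n$ points remain, and finish by repeated hull computations in $O(n\log n)$ time.

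We assume that $n$ is large. Logarithms are in base 2, and $\tilde O$ hides factors $\log^{O(1)}n$. "With high probability" (w.h.p.) means with probability $1-n^{-c}$ for any desired constant $c$. Put
$$\ell=\lfloor\log^{0.01}n\rfloor .$$
We call a quantity *negligible* if it is at most $n/2^{\Omega(\ell)}$; it stays negligible when multiplied by $\tilde O(1)$. The complexity of a convex polytope $Q$ is denoted $|Q|$. A point is *beyond* a facet if it is strictly on the outer side of the facet's plane.

We use two known results throughout.

- Chan's structure [6] maintains $N$ points in $\mathbb R^3$ with $O(\log^4N)$ amortized update time, and finds an extreme point in a given direction in $O(\log^2N)$ time.
- A sample taken at rate $q$ hits, w.h.p., every halfspace with $\Omega(q^{-1}\log n)$ points (the $\varepsilon$-net property).

Let $P=R_0\supseteq R_1\supseteq\cdots$, where each set keeps each point of its predecessor independently with probability $1/2$. Let $Q_{j,t}=\operatorname{conv}(R_j\cap P_t)$. Our first lemma shows that we can afford to write down a sample hull anew in every round.

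**Lemma 2.1.** *For every $j$, both $\sum_t|Q_{j,t}|$ and $\sum_t|(R_j\cap P_t)\setminus Q_{j+1,t}|$ have expectation $O(n)$.*

*Proof.* Let $q=2^{-j}$, and suppose that $p$ is deleted in round $t+u$. Each of the $u$ preceding layers contains four points whose hull contains $p$. Let $W$ consist of these $4u$ points. Every halfspace containing $p$ contains at least $u$ points of $W$.

If $p\notin\operatorname{conv}(R_j\cap W)$, then either $|R_j\cap W|\le3$, or three points of $R_j\cap W$ span a halfspace with at least $u$ points of $W$ and none of $R_j\cap W$. This has probability $O((1+uq)^3e^{-uq})$. Summing over $u$, the expected number of rounds in which $p$ is live and outside $\operatorname{conv}(R_j\cap P_t\setminus\{p\})$ is $O(2^j)$. This number is independent of the event $p\in R_j$, which has probability $2^{-j}$. Applying the bound for $j$ and for $j+1$ gives the two claims. ∎

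**Lemma 2.2.** *Suppose that in every round we are given $Q_{j+1,t}$ and the points of $R_j\cap P_t$ outside it, each with one facet that it lies beyond. Then we can compute all the $Q_{j,t}$ in $O(n)$ total expected time.*

*Proof.* The facets that a point lies beyond form a connected patch, so graph searches give all conflict lists. We then insert the points one at a time, as Clarkson and Shor [10] do.

Call a pair of adjacent facets a *hinge*, and say that a point conflicts with it if it is beyond either facet. The running time is proportional to the sum, over the hinges that ever appear, of one plus the number of conflicting points of $R_j$. Such a hinge has its four vertices in $R_j$ and no conflicting point in $R_{j+1}$.

Let $q=2^{-j-1}$. A potential hinge with $k$ conflicting points in $P_t$ has expected cost at most
$$(2q)^4(1-q)^k(1+2qk)=O\big((q/2)^4(1-q/2)^k\big).$$
Summed over all potential hinges, this is $O(\mathbb E|Q_{j+2,t}|)$. Now apply Lemma 2.1. ∎

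Fix $J=\lceil c_0\log\log n\rceil$ for a large constant $c_0$, and write $Q_t=Q_{J,t}$. These polytopes shrink as $t$ grows. W.h.p. they are full-dimensional, and by the $\varepsilon$-net property:

> $(\ast)$ Every live point outside $Q_t$ lies in a halfspace with $\tilde O(1)$ live points. Hence it is deleted within $\tilde O(1)$ rounds.

To *watch* a point $v\in\mathbb R^3$ means to be told in the first round in which $v\notin Q_t$.

**Lemma 2.3.** *W.h.p., we can watch polynomially many points, given on-line, and also maintain the vertex set of $Q_t$. The total time is $\tilde O(1)$ per watched point and per point of $R_J$, with an exponent independent of $c_0$.*

*Proof.* Put $R_J$ in random order $p_1,p_2,\ldots$. Our answers do not depend on this order, so neither do the watched points. Build a balanced tree over the order, with Chan's structure at each node. In $\tilde O(1)$ time we can then find the first live point after a given position that lies in a given halfspace.

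We use the following consequence of backwards analysis. Suppose that a monotone set function always attains its value on a subset of size at most 4. Then its value changes at the $x$-th prefix with probability at most $4/x$, whatever the later elements are. So it changes $O(\log n)$ times w.h.p. We apply this to polynomially many functions.

Fix $v$. For a set $F$ of at most three points, let $\mathrm{first}(F)$ be the least $x$ such that $v$ is in the hull of $F$ and the live points among $p_1,\ldots,p_x$. Note that $v\notin\operatorname{conv}S$ if and only if the system $a\cdot(p-v)\ge1$, $p\in S$, has a solution $a$.

To compute $\mathrm{first}(F)$, we minimize $\|a\|$ by Seidel's algorithm [19], taking $F$ first and then the live points in order, until the system becomes infeasible. As in Eppstein [12], we use the tree to jump to the next violated constraint. The recursion has constant depth and each call meets $O(\log n)$ violations, so the time is $\tilde O(1)$.

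If $\mathrm{first}(\emptyset)$ does not exist, we report $v$. Otherwise we choose $x_1=\mathrm{first}(\emptyset)$, $x_2=\mathrm{first}(\{p_{x_1}\})$, and so on, until the hull of the chosen points contains $v$. The indices decrease. By minimality, no chosen point can be replaced by live points that precede it, so Carathéodory's theorem implies that at most four are chosen. They form the *certificate* of $v$, and we recompute it only when one of them is deleted.

Let $T_F(x)$ be the last round in which $v$ is in the hull of $F$ and the points among $p_1,\ldots,p_x$ that are then live. If $\mathrm{first}(F)=x$ in round $t$, then $T_F(x)\ge t>T_F(x-1)$. Thus $\mathrm{first}(F)$ takes $O(\log n)$ values over all rounds, and $v$ has $O(\log^4n)$ certificates in total.

For $v\in R_J$, the same procedure with $v$ itself skipped detects when $v$ becomes a vertex. ∎

For large $c_0$, the time spent on $R_J$ is $O(n)$. We compute each $Q_t$ from its vertices, in $O(n\log n)$ total expected time by Lemma 2.1. It remains to supply the input of Lemma 2.2 for $j=J-1,\ldots,0$.

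## 3 A Static Decomposition

### 3.1 Groupings

Fix an open box $B\supset P$. A *cell* is an intersection of $B$ with $O(\ell)$ open halfspaces.

**Definition 3.1.** A *grouping* of a point set is a partition into *groups*, each with a cell containing it. A group is *plain* if its cell is $B$, and *proper* otherwise. The *stabbing number* is the largest number of groups whose cells are met by one line. A *$g$-cover* is a grouping with stabbing number at most $g^{0.01}$ in which all groups have at most $g$ points and all proper groups have at least $g^{0.9}$.

**Lemma 3.2.** *(a) Consider a grouping with stabbing number $\mu$ and $s$ proper groups, and a convex polytope $Q$ with triangulated boundary. There are $O(\mu|Q|+\ell s)$ pairs of a triangle and a group whose cell it meets.*

*(b) Two families of $s_1$ and $s_2$ cells, with stabbing numbers $\mu_1$ and $\mu_2$, have $\tilde O(s_1\mu_2+s_2\mu_1)$ intersecting pairs.*

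*Proof.* (a) There are $O(\mu|Q|)$ pairs in which the group is plain or an edge of the triangle meets the cell. In any other pair $(f,\Delta)$, the whole section of $\Delta$ by the plane of $f$ lies in $f$, and some vertex of $\Delta$ is beyond $f$.

No vertex is beyond two such triangles. Otherwise, join a point of $\Delta$ near this vertex to a point of $\Delta\cap\operatorname{int}Q$. The segment meets both triangles but crosses $\partial Q$ only once, so it meets an edge of both, a contradiction. Thus each cell is in $O(\ell)$ such pairs.

(b) Shrink the cells slightly to closed polytopes, preserving all intersections. If two of these intersect, an edge of one meets the other. ∎

A *packet* is a set of points together with a cell containing it.

**Lemma 3.3.** *Consider a grouping with group sizes at most $g$, stabbing number $\mu$, and $s$ proper groups. In $O(\log g)$ time per point, we can divide each group $G$ into $O(1+|G|/g^{0.1})$ packets with the following property. For every convex polytope $Q$, the packets whose cells meet $\partial Q$ hold $\tilde O((\mu|Q|+s)g^{0.7})$ points.*

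*Proof.* Matoušek's partition theorem [16] divides $G$ into subsets of size $\Theta(g^{0.1})$, enclosed in simplices, so that every plane crosses $O((g^{0.9})^{2/3})$ simplices. It takes $O(|G|\log g)$ time. A smaller group forms a single packet. Clip the simplices to the cell of $G$. Each pair counted in Lemma 3.2(a) then accounts for $O(g^{0.7})$ points. ∎

We also need the Dobkin–Kirkpatrick hierarchy [11] in the following form. It is obtained by repeatedly dropping an independent set of low-degree facets.

**Lemma 3.4.** *Let $K$ be what remains of $\overline B$ after removing $k$ open halfspaces, and suppose that $K$ has nonempty interior. In $O(k\log k)$ time we can find polytopes $K=K^0\subset K^1\subset\cdots\subset\overline B$ as follows. After redundant halfspaces are discarded, each $K^{d+1}$ arises by dropping a constant fraction of the halfspaces that define $K^d$. The sets $h\cap K^{d+1}$, for the dropped halfspaces $h$, are disjoint and have $O(1)$ facets each.*

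We call the interiors of these sets the *pockets of rank $d$*. A line meets at most two pockets of each rank. Indeed, if it met three, the halfspace of the middle one would contain a point of one of the others.

### 3.2 Extracting cells greedily

A set $Y$ is *$k$-shallow* if each of its points lies in a halfspace with at most $k$ points of $Y$. Subsets of a $k$-shallow set are $k$-shallow. The next lemma is the heart of the algorithm.

**Lemma 3.5.** *Let $V\subseteq P$, $\varphi\ge2^\ell$, $r\ge\varphi^2$ and $|V|\ge r^8$. Given a uniformly random subset $S\subseteq V$ of size $r^8$, we can compute in $r^{O(1)}$ time a list of at most $r$ cells, with $O(1)$ facets each, that has the following properties w.h.p. Assign each point of $V$ to the first cell containing it, and let $V_0$ be the set of unassigned points.*

1. *Each cell is assigned between $|V|/(2r)$ and $3|V|/r$ points.*
2. *Every line meets at most $\varphi^2$ of the cells.*
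3. *Every $(|V|/r)$-shallow subset of $V_0$ has at most $|V|/\varphi$ points.*

*Proof.* Let $\mathcal H$ contain the two open sides of one plane for each way of splitting $S$ by a plane. Let $\mathcal C$ be the family of intersections of $B$ with at most $b$ members of $\mathcal H$, where the constant $b$ exceeds the number of facets of a pocket.

Choose $r^{O(1)}$ test lines such that every line meets the same members of $\mathcal C$ as some test line. This takes $r^{O(1)}$ time, by enumerating the sign conditions of $r^{O(1)}$ constant-degree polynomials in a fixed number of variables [3].

The *weight* of a test line is $2^x$, where $x$ is the number of listed cells that it meets. Call a cell of $\mathcal C$ *eligible* if

- it contains exactly $|S|/r$ points of $S$ that lie in no listed cell, and
- the test lines meeting it carry at most a $\varphi^{3/2}/r$ fraction of the total weight.

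We append eligible cells to the list until there are none. This takes at most $r$ steps.

Consider the ranges that are either a constant-size cell minus at most $r$ others, or a symmetric difference of two halfspaces. They cut $n^{O(r)}$ subsets from $V$. By Hoeffding's inequality, w.h.p. the fractions of $S$ and of $V$ in each range differ by at most $r^{-3}$. This gives (1). The final total weight is at most $r^{O(1)}(1+\varphi^{3/2}/r)^r$, so a line meets $O(\varphi^{3/2}+\log r)$ listed cells. This gives (2).

For (3), let $k=|V|/r$, and suppose that $Y\subseteq V_0$ is $k$-shallow with $|Y|>|V|/\varphi\ge\varphi k$. Sample $Y$ at rate $q=1/(k\log n)$. Each point of $Y$ falls outside the hull of the sample with probability at least $1-1/\log n$. Hence there is a sample whose hull has at most $4q|Y|\le r$ facets, leaves at least half of $Y$ outside, and has $O(k\log^2n)$ points of $Y$ beyond each facet.

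Replace the halfspace beyond each facet by the member of $\mathcal H$ that contains the same points of $S$. Each halfspace gains or loses at most $|V|/r^3$ points. What the new halfspaces leave of $\overline B$ has nonempty interior, since otherwise, by Helly's theorem, four of their closures would cover $Y$.

Apply Lemma 3.4. A plane contains at most three points, so the pockets contain at least $|Y|/3$ points of $Y$. Each contains $O(k\log^2n)$ of them, and those with fewer than $2k$ account for at most $8|Y|/\log n$. Thus $\Omega(r/(\varphi\log^2n))$ pockets contain at least $2k$ points of $V_0$, and hence at least $|S|/r$ points of $S\cap V_0$.

Every line meets $O(\log n)$ pockets. So one of these pockets is met by only an $O(\varphi\log^3n/r)\le\varphi^{3/2}/r$ fraction of the weight. Trimming it with one more member of $\mathcal H$ gives an eligible cell, a contradiction. ∎

### 3.3 Refining a cover

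We now apply Lemma 3.5 recursively. Sending every point down the resulting tree would take $\Theta(\log n)$ time per point. We therefore send down only samples, and move the other points by range searching in their old groups.

The input is a $g$-cover of a set $X$ of $N$ points, and parameters $g'$ and $\varphi$ satisfying
$$g^{0.95}\le g'\le g,\qquad \varphi\ge2^\ell,\qquad \varphi^{cm}\le g,\qquad\text{where } m=1+\max\Big\{0,\ \log\frac{\log n}{\log g}\Big\}.\tag{1}$$
Here $c$ is a sufficiently large absolute constant.

The tree $\mathcal T$ is defined as follows. Let $\delta\le0.001$ be a small absolute constant, and put $N_0=N$, $r_d=\lfloor N_d^\delta\rfloor$ and $N_{d+1}=3N_d/r_d$. The root has the set $X$. A node at depth $d$ with set $V$ applies Lemma 3.5 with $r=r_d$. It gets one child for each listed cell, and the points of $V_0$ *stop* at the node. The *leaves* are the nodes at the first depth $d$ with $N_d\le g'/\varphi$. The cell of a leaf is the intersection of the cells on its path.

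**refine**$(X,g',\varphi)$:

1. If $N\le g'$, return $X'=X$ as one plain group, and $U=\emptyset$.
2. Build $\mathcal T$, without computing the sets of its nodes.
3. Send a sample of $X$ at rate $1/\log n$ down $\mathcal T$. *Mark* the pair $(G,v)$ if a sample point of the old group $G$ reaches the leaf $v$.
4. For each marked pair $(G,v)$, move points of $G$ lying in the cell of $v$ to a new group for $v$, until none is left or the new group has $g'$ points.
5. Dissolve the new groups with fewer than $g'^{\,0.99}$ points. Let $X'$ be the union of the others, and let $U=X\setminus X'$.
6. Divide $U$ into packets by Lemma 3.3, using the old grouping.

**Theorem 3.6.** *W.h.p.,* refine *runs in $O(N\log g)$ time, and:*

1. *$X'$ gets a $g'$-cover with stabbing number $\varphi^{O(m)}$, whose proper groups have at least $g'^{\,0.99}$ points.*
2. *Every $g^{0.8}$-shallow subset of $U$ has $\tilde O(N/\varphi)$ points.*
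3. *There are $O(N/g^{0.1})$ packets. For every convex set $Q$, only $\tilde O(N/\varphi)$ points of $U\cap Q$ belong to packets whose cells are not contained in $Q$.*

*Proof.* Assume $N>g'$, so that there are $O(N/g^{0.9})$ old groups.

*The tree.* The depth is $O(m)=O(\log\log n)$. The set of a node at depth $d$ has between $N_d/6^d$ and $N_d$ points, and $6^d=\tilde O(1)$. At the leaves, $N_d\ge(g'/\varphi)^{1-\delta}$, so there are at most $N/g'^{\,0.995}$ leaves. A line meets $\varphi^{O(m)}\le g'^{\,0.01}$ leaf cells. This proves claim 1.

At each internal node we build a point location structure for the arrangement of the planes bounding its listed cells. It has $r_d^{O(1)}$ preprocessing time and $O(\log r_d)$ query time [8]. Sending a point down the tree then takes $O(\sum_d\log r_d)=O(\log n)$ time. To construct the next depth, we send down a fresh sample at rate $1/\log^2n$, which w.h.p. gives every node at least $r_d^8$ random points. For small $\delta$, the remaining work at a node is at most $N_d^{1/2}$. So lines 2 and 3 take $O(Nm)=O(N\log g)$ time.

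*Moving the points.* By Lemma 3.2(b), at most $N/g^{0.88}$ pairs $(G,v)$ have intersecting cells. Store each old group in a partition tree [16], with a count of the unmoved points at each node. One marked pair then costs $\tilde O(g^{0.7})$ time, plus $O(\log g)$ per point moved. So line 4 takes $O(N\log g)$ time, and so do lines 5 and 6.

*Claim 2.* A point of $U$ is of one of four kinds.

- It reaches a leaf, but its pair is unmarked. W.h.p. every pair with $\log^3n$ such points is marked, so there are $\tilde O(N/g^{0.88})$ of these points.
- It reaches a leaf whose group became full. There are at most $N/g'$ such leaves, each reached by at most $g'/\varphi$ points.
- It was in a dissolved group. There are at most $N/g'^{\,0.005}$ of these.
- It stops at an internal node.

The first three kinds total $O(N/\varphi)$. For the last kind, every internal node has $|V|/r\ge g^{0.8}$. By Lemma 3.5(3), a $g^{0.8}$-shallow set has at most $N/\varphi$ points stopping at each depth.

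*Claim 3.* The number of packets follows from Lemma 3.3. Let $Y=U\cap Q$. If $|Y|\le g^{0.8}$, apply claim 2. Otherwise, the $\varepsilon$-net property gives a polytope $K$, spanned by $\tilde O(N/g^{0.8})$ points of $Y$, with at most $g^{0.8}$ points of $Y$ beyond each facet.

The set $Y\setminus K$ is $g^{0.8}$-shallow, so claim 2 applies to it. Now consider a point of $Y\cap K$ whose packet's cell is not contained in $Q$. Since $K\subseteq Q$, this cell meets $\partial K$. By Lemma 3.3, the number of such points is
$$\tilde O\big((g^{0.01}N/g^{0.8}+N/g^{0.9})\,g^{0.7}\big)=\tilde O(N/g^{0.09})=\tilde O(N/\varphi).\qquad∎$$

*Remark.* The bound in claim 3 does not depend on the number of facets of $Q$.

## 4 The Peeling Algorithm

### 4.1 Description

Let $i_0$ be a large constant, and define
$$\lambda_i=2^{\lceil(i_0/i)^{98}\log n\rceil},\qquad g_i=\lambda_i^{\,i},\qquad\varphi_i=\lambda_i^{300/i}.$$
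There are *levels* $i=i_0+1,\ldots,\ell$, followed by a *bottom level* with index $\ell+1$. For $i_0<i\le\ell+1$, direct calculation gives
$$\lambda_i^{1/i}\ge2^\ell,\qquad\lambda_{i-1}/\lambda_i\le\lambda_i^{200/i},\qquad g_{i-1}^{0.95}\le g_i\le g_{i-1}.\tag{2}$$
Whenever $g\ge\lambda_i$, the quantity $m$ in (1) is $O(\log i)$, with a constant independent of $i_0$. So for large $i_0$, condition (1) permits $\varphi=\lambda_i^2$ when $g=g_i$, and $\varphi=\varphi_i$ for every $g\ge\lambda_i$.

We give the first round a number chosen uniformly from $\{1,\ldots,\lambda_{i_0}\}$. Then each round has a number divisible by $\lambda_i$ with probability $1/\lambda_i$.

The algorithm may declare a point *special*. Such a point is withdrawn from the levels and watched individually. The other live points are *ordinary*, and all operations below skip points that are special or deleted. We also watch the vertices of each packet's cell, so that we know when it ceases to be contained in $Q_t$.

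Level $i$ has the following components.

- A *home grouping*, which is the union of the covers with which points have arrived at the level.
- A list $W_i$ of recent arrivals. Every $\lambda_i$ rounds, these are turned into a *class* and stored in *class packets*.
- A list $D_i$ of the points recently released from class packets.
- Some *temporary packets*.

For a set $X$ of points at level $i$, we obtain $\mathrm{cover}_i(X)$ by restricting the home grouping to $X$. If a proper group has fewer than $g_i^{0.9}$ points in $X$, these points become special.

**round**$(t)$:

1. Let $X=P$, as one plain group, in the first round, and $X=\emptyset$ otherwise.
2. For $i=i_0+1,\ldots,\ell$, do lines 3–6.
3. &emsp;The points of $X$ *arrive*: add their cover to the home grouping, and add them to $W_i$.
4. &emsp;Open the class packets of level $i$ whose cells are not contained in $Q_t$. Add their points to $D_i$ and to $X$.
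5. &emsp;Call refine$(\mathrm{cover}_i(X),g_{i+1},\lambda_i^2)$. Keep the packets as temporary packets, and replace $X$ by $X'$.
6. &emsp;Open the temporary packets of level $i$ whose cells are not contained in $Q_t$. Make their points special.
7. Pass $X$ to the bottom level, which computes $\operatorname{conv}P_t$. Output and delete its vertices.
8. If $\lambda_i$ divides $t$ for some $i_0<i\le\ell$, take the smallest such $i$ and do lines 9–11.
9. &emsp;Make the points of $D_i,\ldots,D_\ell$ special.
10. &emsp;Erase levels $i+1,\ldots,\ell+1$ and the temporary packets of level $i$.
11. &emsp;Turn $W_i$ into a class, and empty $W_i$ and $D_i$.

In line 11 we start from $\mathrm{cover}_i(W_i)$. We call refine repeatedly, with $g'=\max\{g^{0.95},\lambda_i\}$ and $\varphi=\varphi_i$, each time on the previous output $X'$, until we have a $\lambda_i$-cover. We divide this cover into packets by Lemma 3.3. These packets, together with those produced by the calls, are the packets of the class.

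### 4.2 Analysis

An *epoch* of level $i$ is a maximal sequence of rounds in which it is not erased. It lasts at most $\lambda_{i-1}$ rounds; for the first level this holds because $\lambda_{i_0}\ge n$. One cover arrives per round. By Theorem 3.6, the home grouping therefore has stabbing number $\lambda_i^{O(\log i)}\le g_i^{0.01}$, and $\mathrm{cover}_i(X)$ is indeed a $g_i$-cover. The same bound holds at the bottom level.

**Lemma 4.1.** *In line 7, every ordinary point outside $Q_t$ has arrived at the bottom level in its current epoch.*

*Proof.* After line 7, every ordinary point is in an unopened packet or at the bottom level. Lines 3–7 establish this in the first round and preserve it later. A point stored in a structure erased by line 10 went through line 5 at level $i$ since $W_i$ was last emptied. It is therefore in $D_i$ or $W_i$, and is handled by line 9 or line 11. Finally, in line 7 the cells of all unopened packets are contained in $Q_t$. ∎

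**Lemma 4.2.** *At most $in$ points arrive at level $i$, counted with multiplicity. W.h.p. the total time outside the bottom level, apart from watching, is $O(n\log n)$, and the number of packets is negligible.*

*Proof.* A point that enters $D_i$ is deleted or made special before it can enter another class of level $i$. So line 4 releases each point at most once at each level. Hence level $i+1$ has at most $n$ more arrivals than level $i$.

Each arrival joins at most one class of its level. The costs of the calls in line 11 decrease geometrically. By Theorem 3.6, the total time is
$$\sum_{i=i_0+1}^{\ell}O(in\log g_i)=\sum_{i>i_0}O(i^{-96}\,n\log n)=O(n\log n).$$
Level $i$ creates $\tilde O(n/\lambda_i^{0.1})$ packets, plus at most one for each of its $O(1+n/\lambda_i)$ classes. This is negligible by (2). ∎

**Lemma 4.3.** *The expected number of special points created outside the bottom level is negligible.*

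*Proof.* Fix a level $i$. There are three sources of special points.

*Small groups.* Each proper home group has at least $g_i^{0.99}$ points when it arrives. It takes part in at most $2\lambda_{i-1}$ calls to $\mathrm{cover}_i$, and loses fewer than $g_i^{0.9}$ points in each. The total is $\tilde O(n\lambda_{i-1}/g_i^{0.09})$.

*Temporary packets.* Consider one call in line 5, on $N$ points. In any round $t$, its packets whose cells are not contained in $Q_t$ hold $\tilde O(N/\lambda_i^2)$ live points. For the points in $Q_t$, this is claim 3 of Theorem 3.6. For those outside $Q_t$, it follows from claim 2 and $(\ast)$. The packets exist for at most $\lambda_i$ rounds, so the total over all calls is $\tilde O(n/\lambda_i)$.

*Survivors in $D_i$.* These are made special only in rounds $t$ divisible by $\lambda_i$. By $(\ast)$, the number of live points outside $Q_t$, summed over all rounds, is $\tilde O(n)$. By the random numbering, survivors outside $Q_t$ contribute $\tilde O(n/\lambda_i)$ in expectation.

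Any other survivor lies in $Q_t$ and came from a class packet whose cell is not contained in $Q_t$. By Theorem 3.6 and Lemma 3.3, a class $C$ has at most
$$\tilde O\Big(\frac{|C|}{\varphi_i}+\Big(\lambda_i^{0.01}|Q_t|+\frac{|C|}{\lambda_i^{0.9}}\Big)\lambda_i^{0.7}\Big)=\tilde O\Big(\frac{|C|}{\varphi_i}+\lambda_i^{0.71}|Q_t|\Big)$$
such points. Let $\beta=\lambda_{i-1}/\lambda_i$. An epoch has at most $\beta$ classes and at most $\beta$ rounds divisible by $\lambda_i$. By Lemma 2.1 and the random numbering, the expected total is
$$\tilde O\Big(\frac{\beta n}{\varphi_i}+\beta\lambda_i^{0.71}\cdot\frac n{\lambda_i}\Big)=\tilde O\big(n/\lambda_i^{100/i}\big).$$

All these bounds are negligible by (2). ∎

## 5 The Bottom Level

Fix an epoch of the bottom level. It has at most $\Lambda=\lambda_\ell$ rounds. Let $N$ be the number of points arriving in it, let $g=g_{\ell+1}$, and let $\gamma=\log g$. Then $g\ge\Lambda^{100}$ and $\ell\le\gamma=O(\ell^3)$. The home grouping has group sizes at most $g$, stabbing number at most $g^{0.01}$, and at most $N/g^{0.99}$ proper groups.

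We can now afford several factors of $\gamma$ per point, so we may store each group in Chan's structure. On the other hand, the sample hulls have $O(n)$ facets for each $j$, so we need groupings whose stabbing number is well below $\log n$.

### 5.1 Probing a grouping

To *probe* a grouping with a convex polytope $Q$ means to report its points outside $Q$, each with a facet that it lies beyond.

**Lemma 5.1.** *Consider a grouping with group sizes at most $g$, stabbing number $\mu$, and $s$ proper groups. With $O(\gamma^4)$ time per point for preprocessing and deletions, a probe that reports $k$ points takes amortized time $O((\mu|Q|+k)\gamma^4)+\tilde O(s)$.*

*Proof.* Triangulate $\partial Q$. For each group we find a list of triangles such that each of its points outside $Q$ is beyond one of them. For each listed triangle, we remove the points beyond it from the group's structure by repeated extreme-point queries. Afterwards we reinsert them.

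For a plain group we list all triangles. For a proper group with cell $\Delta$, we use the Dobkin–Kirkpatrick hierarchies of $Q$ and its polar. They take $O(|Q|)$ time to build, and answer separation, ray shooting and linear programming queries in $\tilde O(1)$ time [11]. We test $Q$ against a closed polytope $\Delta'\subset\Delta$ that contains the group. It is obtained during preprocessing by shifting each facet of $\Delta$ to the nearest point of the group.

If $\Delta'$ and $Q$ are disjoint, we maximize a separating linear function over $Q$. The optimum is certified by at most three facets, and every point of $\Delta'$ is beyond one of them.

Otherwise we obtain a point $y\in\Delta\cap\operatorname{int}Q$. We shoot a ray from $y$ to each vertex of $\Delta$ outside $Q$. Starting from the triangles hit, we search $\partial Q$ across the edges that meet $\Delta$, in $O(\ell)$ time per triangle.

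To see that this suffices, let $x\in\Delta\setminus Q$, and let the segment $yx$ leave $Q$ through the triangle $f$. Then $x$ is beyond $f$, and so is some vertex $v$ of $\Delta$. As $x$ slides to $v$ it stays beyond $f$, and the exit point of $yx$ moves continuously in $\partial Q\cap\Delta$. So the search finds $f$.

The total length of the lists is $O(\mu|Q|+\ell s)$ by Lemma 3.2(a). ∎

### 5.2 Computing the hulls

We use the binary logarithmic method twice. Here this means that one set is added per round, and two sets spanning equally many rounds are merged and rebuilt. Over $\Lambda$ rounds, $O(\gamma)$ sets exist at any time, and each point belongs to $O(\gamma)$ sets in total.

The arrivals are kept in this way in sets called *cohorts*. A cohort $C$ has a shrinking polytope $K_C$, which is $\overline B$ when the cohort is built. Its points outside $K_C$ are *exposed*. The exposed points of each cohort are kept, again by the logarithmic method, in sets called *batches*.

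**bottom**$(X,t)$:

1. Add $X$ as a cohort and perform the merges. For each cohort $C$, do lines 2–4.
2. &emsp;Draw $\Theta(\log n)$ independent samples of $C$, each of size $\Theta(|C|\log n/g)$. Intersect $K_C$ with their hulls.
3. &emsp;Probe the unexposed points of $C$ with $K_C$, using the home grouping. Add the reported points as a batch and perform the merges.
4. &emsp;Apply Lemma 3.4 to $K_C$, and let $d=O(\gamma)$ be such that at most $|K_C|/g$ of the halfspaces remain in $K_C^d$. Group the new batch by the pockets of rank less than $d$. Make its other points special.
5. For $j=J-1,\ldots,0$, do lines 6–7.
6. &emsp;Probe the points of $R_j$ in each batch with $Q_{j+1,t}$, using the batch's own grouping. Test the special points of $R_j$ outside $Q_t$ individually by ray shooting.
7. &emsp;Compute $Q_{j,t}$ by Lemma 2.2.

Here $|C|$ counts the ordinary points. Once $|C|\le5g$, we replace lines 2–4 by declaring all of $C$ exposed and dividing each new batch into at most five plain groups.

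In line 4, we probe the batch with $K_C^0,\ldots,K_C^d$, using the home grouping. A point of $K_C^{e+1}\setminus K_C^e$ lies beyond just one facet of $K_C^e$, and this facet identifies its pocket.

**Lemma 5.2.** *W.h.p.,* bottom *computes $Q_{0,t}=\operatorname{conv}P_t$ in every round and creates a negligible number of special points. Its total expected time is $O(n\ell^{22})$, plus $\tilde O(1)$ per special point.*

*Proof.* W.h.p. every facet of a sample hull in line 2 has at most $g$ points of $C$ beyond it. So when $|C|>5g$, Helly's theorem shows that $K_C$ has nonempty interior. It also follows that each pocket holds at most $g$ points of the batch. Only $O(\gamma)$ ranks are used, so the grouping of a batch has stabbing number $O(\gamma)$.

*Correctness.* Let $p$ be an ordinary point outside $Q_t$. By Lemma 4.1 it belongs to a cohort. By $(\ast)$ it lies in a halfspace with $\tilde O(1)$ live points, and each sample in line 2 misses this halfspace with probability at least $1/2$. So w.h.p. $p$ is exposed, and it is in a batch unless it has just become special. Since $Q_{j+1,t}\supseteq Q_t$, line 6 supplies the input required by Lemma 2.2.

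*Special points.* Whenever $K_C$ is used, we have $N>g$ and $|K_C|=\tilde O(\Lambda N/g)$. A point made special in line 4 either lies in one of the at most $|K_C|/g$ remaining halfspaces, or lies on a facet plane of $K_C$. There are $O(|K_C|)$ such points. Line 4 is executed $\tilde O(\Lambda)$ times in the epoch, so it creates $\tilde O(\Lambda^2N/g)$ special points. Summed over the epochs, this is negligible.

*Time.* Lines 2–4 make $\tilde O(\Lambda)$ probes in the epoch. Apart from the reported points, each costs
$$\tilde O\big(g^{0.01}\cdot\Lambda N/g+N/g^{0.99}\big),$$
for a total of $O(N)$. The same total covers the construction of the polytopes $K_C$ and their hierarchies. It also covers the terms $\tilde O(s)$ in line 6, since a batch has at most $|K_C|$ proper groups.

Each arrival belongs to $O(\gamma^2)$ batches. In each, it is reported $O(\gamma)$ times in line 4 and inserted into $O(J)$ structures, one for each $R_j$ containing it. This costs $O(\gamma^7)$ per arrival, and there are $O(\ell n)$ arrivals in all.

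Line 6 probes $O(\gamma^2)$ batches, each with stabbing number $O(\gamma)$. Its remaining cost is $O(\gamma^7)$ per facet of $Q_{j+1,t}$ and $O(\gamma^4)$ per reported point. By Lemmas 2.1 and 2.2, lines 5–7 take $O(J\gamma^7n)$ expected time over all rounds. By $(\ast)$, each special point is tested in only $\tilde O(1)$ rounds. Since $\gamma^7=O(\ell^{21})$ and $J\le\ell$, the bound follows. ∎

### 5.3 Proof of Theorem 1.1

Suppose that all the high-probability events occur. Then the output is correct by Lemma 5.2, and the expected time consists of four parts.

- The polytopes $Q_t$ take $O(n\log n)$ time, by Section 2.
- Levels $i_0+1,\ldots,\ell$ take $O(n\log n)$ time, by Lemma 4.2.
- The bottom level takes $O(n\ell^{22})=o(n\log n)$ time, by Lemma 5.2.
- Each packet and each special point costs $\tilde O(1)$ more time, by Lemmas 2.3 and 5.2. Their expected number is negligible, by Lemmas 4.2, 4.3 and 5.2.

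By Markov's inequality, with probability at least $1/2$ the algorithm gives the correct answer within a suitable $O(n\log n)$ time limit. We can verify an answer in $O(n\log n)$ time, by checking that the reported sets partition $P$, that each is in convex position, and that each lies inside the hull of its predecessor. We restart whenever the time limit is exceeded or the verification fails. ∎

## 6 Discussion

We have made no attempt to optimize the constants, and the algorithm is not meant to be practical.

The analysis depends on the fact that a whole layer is deleted in each round. This is what bounds the total size of the sample hulls in Lemma 2.1. Our result therefore does not give a faster data structure for arbitrary deletions. Theorem 3.6, however, makes no reference to peeling, and may be useful for other problems in which a point set is compared with many large convex polytopes.

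We leave the following questions open:

(a) Can the 3-d convex layers be computed in $O(n\log n)$ time deterministically?

(b) Can the first $k$ layers be computed in $O(n\log H)$ time, where $H$ is their total size, as they can in 2-d [17]?

## References

1. P. Afshani, J. Barbay, and T. M. Chan. Instance-optimal geometric algorithms. *J. ACM* 64, 2017.
2. P. K. Agarwal and J. Matoušek. Dynamic half-space range reporting and its applications. *Algorithmica* 13, 1995.
3. S. Basu, R. Pollack, and M.-F. Roy. *Algorithms in Real Algebraic Geometry*. 2nd ed., Springer, 2006.
4. J. L. Bentley and J. B. Saxe. Decomposable searching problems I: static-to-dynamic transformation. *J. Algorithms* 1, 1980.
5. T. M. Chan. A dynamic data structure for 3-D convex hulls and 2-D nearest neighbor queries. *J. ACM* 57, 2010.
6. T. M. Chan. Dynamic geometric data structures via shallow cuttings. *Discrete Comput. Geom.* 64, 2020.
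7. B. Chazelle. On the convex layers of a planar set. *IEEE Trans. Inform. Theory* 31, 1985.
8. B. Chazelle. Cutting hyperplanes for divide-and-conquer. *Discrete Comput. Geom.* 9, 1993.
9. B. Chazelle and E. Welzl. Quasi-optimal range searching in spaces of finite VC-dimension. *Discrete Comput. Geom.* 4, 1989.
10. K. L. Clarkson and P. W. Shor. Applications of random sampling in computational geometry, II. *Discrete Comput. Geom.* 4, 1989.
11. D. P. Dobkin and D. G. Kirkpatrick. Determining the separation of preprocessed polyhedra: a unified approach. *Proc. ICALP*, 1990.
12. D. Eppstein. Dynamic three-dimensional linear programming. *ORSA J. Comput.* 4, 1992.
13. S. Har-Peled and M. Jones. On separating points by lines. arXiv:1706.02004.
14. J. Hershberger and S. Suri. Applications of a semi-dynamic convex hull algorithm. *BIT* 32, 1992.
15. H. Kaplan, W. Mulzer, L. Roditty, P. Seiferth, and M. Sharir. Dynamic planar Voronoi diagrams for general distance functions and their algorithmic applications. *Discrete Comput. Geom.* 64, 2020.
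16. J. Matoušek. Efficient partition trees. *Discrete Comput. Geom.* 8, 1992.
17. F. Nielsen. Output-sensitive peeling of convex and maximal layers. *Inform. Process. Lett.* 59, 1996.
18. M. H. Overmars and J. van Leeuwen. Maintenance of configurations in the plane. *J. Comput. System Sci.* 23, 1981.
19. R. Seidel. Small-dimensional linear programming and convex hulls made easy. *Discrete Comput. Geom.* 6, 1991.
20. M. Sharir and S. Zaban. Output-sensitive tools for range searching in higher dimensions. arXiv:1312.6305.
21. H. Wang. Dynamic 3D convex hulls revisited and applications. *Proc. SODA*, 2026; with erratum, arXiv:2602.18653.
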